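\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\F{{\bf F}}\def\PP{{\bf P}^1}
\def\O{{\mathscr O}}\def\G{{\mathscr G}}\def\K{{\mathscr K}}
\def\Qbar{\overline{\bf Q}}\def\rb{\overline\rho}\def\Vb{\overline V}
\def\bmu{{\boldsymbol\mu}}\def\bDelta{{\boldsymbol\Delta}}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Res}{Res}
\def\mat#1#2#3#4{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}

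\begin{document}
\title[Wild supercuspidal Kisin rings]{Reduction modulo $p$ and Kisin rings\\ for wild supercuspidal types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p\geq5$, we compute, in all regular weights, the reduction modulo $p$ of the two-dimensional de Rham representations of $\G_{\Q_p}$ whose type is a wild supercuspidal induced from $\Q_{p^2}$. This determines the corresponding Kisin rings, with $p$ inverted, for every residual representation.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
{\small\tableofcontents}

\section*{Introduction}
For $\G_{\Q_p}$ and in dimension $2$, a Kisin ring of supercuspidal type is the ring of bounded functions on an open subset of the projective line of Hodge filtrations \cite{CDN,Roz}. We determine these open subsets, with no bound on the weight or the conductor, for the wild types coming from $F=\Q_{p^2}$.

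Let $p\geq5$ and $h\geq1$, and let $L\subset\Qbar_p$ be a large finite extension of $\Q_p$. Let $M$ be a $(\varphi,N,\G_{\Q_p})$-module of rank $2$ whose Weil representation is induced from a character of $F^*$, the quotient of this character by its conjugate being wildly ramified. By class field theory, we may assume after a twist that
$$M=\Q_p^{\rm nr}\otimes W,\qquad W={\rm Ind}_{\G_F}^{\G_{\Q_p}}(\eta^i\theta)=Le_1\oplus Le_2,\qquad \varphi={\rm Frob}\otimes\varpi,\quad\varpi^2=-p^h.$$
Here $\theta$ is a character of order $p^n$, $n\geq1$, of the anticyclotomic $\Z_p$-extension of $F$, $\eta$ is the Teichm\"uller lift of $\omega_2^{p^n}$, and $i\in\Z$. The group $\G_F$ acts on $e_1$ by $\eta^i\theta$, and $e_2$ is a Galois conjugate of $e_1$. Multiplication $\Qbar_p\otimes L\to\Qbar_p$ identifies $M_{\rm dR}$ with $W$. For $z\in\PP(\Qbar_p)$, give $M_{\rm dR}$ the filtration with jumps $0,h$ for which ${\rm Fil}^h$ is spanned by $e_1+ze_2$, and put
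$$V_z={\rm Hom}_{\varphi,{\rm Fil}}(M,{\bf B}_{\rm cris}),\qquad U_{\rb}=\{z:\ \Vb_z\cong\rb\},$$
where $\Vb_z$ is the semisimplified reduction. The $V_z$ are all the representations of weights $0,h$ and type $M^*$. The Kisin ring $R_{\rb}$ (it is $R^{[0,h]}_{M^*,\rb}$ in \cite{CDN}) is the ring of bounded analytic functions on $U_{\rb}$.

Let $\zeta$ be a root of unity of order $p^n$. Put $N=hp^n$, $a=N-i$, $\upsilon=v(\zeta-1)$ and, for $0<m<N$,
$$\ell_m=\begin{cases}v(\zeta^m-1)&\text{if $p^n\nmid m$,}\\ n+1+v(d(h-d))&\text{if $m=dp^n$.}\end{cases}$$
For $m\in\Z$, define integers $c_m,j_m,b_m$ by
$$j_m=2m+(p+1)c_m-a\in\{0,\dots,p\},\qquad b_m=a-c_m-m.$$
Formula \eqref{zm} below defines $z_0,\dots,z_{N-1}\in L^*$ as quotients of explicit determinants. We shall prove that
\begin{equation}\label{vzm}
v(z_m)=\tfrac12\Big(\sum_{m<l<N}\ell_l-\sum_{0<l\leq m}\ell_l\Big)+\upsilon\Big(1+\Big\lfloor\frac{2m-a}{p+1}\Big\rfloor+\Big\lfloor\frac{2m+1-a}{p+1}\Big\rfloor-\frac{2i}{p+1}\Big).
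\end{equation}
Put $z_m=0$ for $m<0$ and $z_m=\infty$ for $m\geq N$. For $0\leq m\leq N$ let $\Omega_m=\{|z_{m-1}|<|z|<|z_m|\}$, with the convention that $0\in\Omega_0$ and $\infty\in\Omega_N$. The \emph{walls} are the sets ${\mathscr W}_m=\{|\xi_m(z)|\leq1\}$, where
$$\xi_m(z)=\begin{cases}
z/z_m&\text{if $2\leq j_m\leq p-3$ and $0\leq m<N$,}\\
z/z_m+z_{m-2}/z&\text{if $j_m=1$ and $0\leq m\leq N+1$,}\\
z/z_m+z_{m-1}/z&\text{if $j_m=0$ and $0\leq m\leq N$.}
\end{cases}$$
Finally, for $\xi\in\overline\F_p$, put
$$\rb(j,\xi)=\begin{cases}
\nr(\xi)\oplus\omega^j\nr(\xi^{-1})&\text{if $j>0$, $\xi\neq0$,}\\
\ind(\omega_2^j)&\text{if $j>0$, $\xi=0$,}\\
\nr(\lambda)\oplus\nr(\lambda^{-1}),\ \text{where }\lambda+\lambda^{-1}=\xi,&\text{if $j=0$.}
\end{cases}$$

\begin{theo}\label{main}
{\rm (i)} If $z\in{\mathscr W}_m$, then $\Vb_z\cong\omega^{b_m}\otimes\rb\big(j_m,\overline{\xi_m(z)}\big)$.

{\rm (ii)} If $z$ lies on no wall, then $z\in\Omega_m$ for some $m$ with $2\leq j_m\leq p-1$, and for every such $m$
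$$\Vb_z\cong\omega^{b_m}\otimes\ind(\omega_2^{j_m})=\ind\big(\omega_2^{a+(p-1)m}\big).$$
\end{theo}

For rational $\ell>0$ let $A_\ell=\big(\O_L[[X,Y]]/(XY-q)\big)[\frac1p]$, where $v(q)=\ell$. Let $A_\infty=\O_L[[X]][\frac1p]$, and put $\ell_0=\ell_N=\infty$.

\begin{theo}\label{rings}
Let $\rb$ be semisimple, of determinant $\omega^a$, and let $L$ be large enough.

{\rm (i)} If $\rb$ is irreducible and is not a twist of $\ind(\omega_2)$ or $\ind(\omega_2^2)$, then $R_{\rb}\cong\prod A_{\ell_m}$. The product is over the $m\in[0,N]$ such that $\omega_2^{a+(p-1)m}$ occurs in the restriction of $\rb$ to inertia.

{\rm (ii)} If $\rb$ restricts to $\omega^b\oplus\omega^{b+j}$ on inertia, with $2\leq j\leq p-3$, then $R_{\rb}\cong\prod A_\infty$. The product is over the $m\in[0,N-1]$ such that $\{b_m,b_m+j_m\}=\{b,b+j\}$ modulo $p-1$.

{\rm (iii)} For every $\rb$, the components of $U_{\rb}$ are open discs or annuli, with one exception: for twists of $\ind(\omega_2^2)$ they may also be complements of three or four closed discs.
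\end{theo}

Both theorems are proved in \S\,\ref{end}. There are three steps.

$\bullet$ On a fundamental annulus for Frobenius, Kisin's $\varphi$-module of $V_z$ is the solution module of a Hermite interpolation problem. Pad\'e approximants provide bases, and in a well chosen basis Frobenius is close to a Fontaine--Laffaille matrix.

$\bullet$ To see this one needs the exact valuations of Hankel determinants of size up to $hp^n$. We lift a generator of wild inertia to a power series, and interpolate the residues along all its periodic cycles in a single family. The cycles force enough zeros on the determinants to factor them completely (th.\,\ref{factor}). This is the heart of the paper.

$\bullet$ The discs found on the walls exhaust the Breuil--M\'ezard multiplicities. It follows that the reduction is constant between walls.

\begin{rema}
(i) Earlier computations mostly concern trianguline representations: see \cite{BLZ,BL} for crystalline ones and \cite{BM,BLL,CG} for semistable ones. For very generic reducible $\rb$ and $p\geq11$, slopes are known in all weights by the ghost theorem \cite{LTXZ}. From it An \cite{An} obtains the components of the Kisin rings of wild \emph{principal series} type, for the same $\rb$; this is the closest result to ours. These methods use an eigenvalue of Frobenius, and the $V_z$ are not trianguline. Tame supercuspidal types were treated in weight $2$ by Savitt \cite{Sav}. For our types we know in the literature only the qualitative results of \cite{CDN,Roz}.

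(ii) We borrow several ideas. Forced zeros at classical weights underlie the ghost series \cite{BP}, and the ring $\Z_p[[w,p/w]]$ comes from \cite{LWX}. Components are counted against Breuil--M\'ezard multiplicities in \cite{Roz,An}. The approximation in lemma \ref{recog} follows Kedlaya \cite{Ked} (see also \cite{BL}), the study of cycles follows Lubin \cite{Lub}, and the matrices of \S\,\ref{pade} are those of \cite{FIK}. For $h=1$, our determinants of size $1$ are resolvents of the kind studied in \cite{BKO}.

(iii) For fixed $M$ up to twist, \eqref{vzm} gives $v(z_0)=h\big(n+\frac12-\frac1{p+1}\big)+O(\log h)$. This measures the disc on which $V_z$ has the reduction of the induced representation $V_0$.

(iv) The rings $R_{\rb}$ occur in the factorization of the $p$-adic \'etale cohomology of the Drinfeld tower \cite{CDN2}.

(v) We do not treat tame types, types induced only from a ramified quadratic extension, or $p\leq3$.
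\end{rema}

\subsection*{Notation}
We write:

\quad$\bullet$ $v$ for the valuation of $\Qbar_p$ with $v(p)=1$; the field $L$ is enlarged whenever needed,

\quad$\bullet$ $\omega$ for the cyclotomic character modulo $p$, and $\omega_2$ for the character modulo $p$ by which $\G_F$ acts on $(-p)^{1/(p^2-1)}$,

\quad$\bullet$ $\ind(\omega_2^k)$ for the irreducible representation of determinant $\omega^k$ containing $\omega_2^k$ on inertia,

\quad$\bullet$ $\nr(\lambda)$ for the unramified character sending arithmetic Frobenius to $\lambda$,

\quad$\bullet$ $j(m,c)=2m+(p+1)c-a$, and $\epsilon(k)=1$ if $p\mid k$, $\epsilon(k)=0$ otherwise.

Vectors are rows. A change of basis $U$ replaces the matrix $A$ of $\varphi$ by $\varphi(U)AU^{-1}$.

\section{Representations of type $M$}
\subsection{A residue functional}
Let $K'/F$ be the extension cut out by $\theta$. It is totally ramified of degree $p^n$ and dihedral over $\Q_p$, so $K'=KF$ with $K/\Q_p$ totally ramified of degree $p^n$. Choose a uniformizer $\pi$ of $K$ whose minimal polynomial $E$ satisfies $E(0)\equiv p\bmod p^2$. Choose $\tilde\pi$ with $\tilde\pi^{p^2-1}=\pi$, and let $K''=K'(\tilde\pi)$. Since $\pi^{p^n}/(-p)$ is a principal unit, $\G_{K'}$ acts on $\tilde\pi$ by $\eta$, and $W$ is a representation of $\Gal(K''/\Q_p)$.

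Let $\sigma$ generate $\Gal(K''/K(\tilde\pi))$; we take $e_2=\sigma e_1$. Let $\gamma$ be the element of order $p^n$ of $\Gal(K''/F)$ with $\theta(\gamma)^2=\zeta$, and put $\pi_k=\gamma^k\pi$. Put $\iota=i/(p+1)$, so that $\iota\equiv-a\bmod p$. Let $u^\iota$ be the branch on the disc $v(u-\pi)>v(\pi)$ whose value at $\pi$ is $\tilde\pi^{(p-1)i}$. Define
$$\mu(f)=\sum_{k\bmod p^n}\zeta^k\Res_{u=\pi_k}\big(f\,u^{\iota}E^{-h}du\big),\qquad \Delta_{m,c}=\det\big(\mu(u^{c+k+l})\big)_{0\leq k,l<m}.$$
We shall see that $\Delta_{m,c}\neq0$ for $0\leq m\leq N$. For $0\leq m<N$, put
\begin{equation}\label{zm}
z_m=(-1)^{m+1}\varpi^{-1}\Delta_{m,c_m}/\Delta_{m+1,c_m-1}.
\end{equation}

\subsection{Kisin's module}
Apply the construction of \cite[\S\,1.2]{Kis} to $K''$, with uniformizer $\tilde\pi$ and variable $\tilde u$. It modifies the constant bundle $F\otimes W$ on the open unit disc at the $p^k$-th roots, $k\geq0$, of the conjugates of $\tilde\pi$. For $k=0$ the modification consists in adding $E^{-h}{\rm Fil}^h$. Remove the origin and take invariants under the tame group $\Gal(K''/K)$. The result is a bundle ${\mathscr M}_z$ on the punctured disc over $L$ with coordinate $u=\tilde u^{p^2-1}$. It has a Frobenius over $u\mapsto u^p$ which is an isomorphism away from $E=0$.

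By \cite[th.\,1.3.8, prop.\,2.1.5]{Kis} and functoriality, ${\mathscr M}_z$ is \'etale over the Robba ring, and its \'etale descent is the $\varphi$-module contravariantly attached to $V_z|_{\G_{K_\infty}}$, where $K_\infty=K(\pi^{1/p^\infty})$. This descent is unique \cite[th.\,6.3.3]{Ked}. The extension $K_\infty/\Q_p$ is totally wildly ramified and $\Vb_z$ is tame, so $\Vb_z$ is determined by its restriction to $\G_{K_\infty}$. The rank one module modulo $p$ with Frobenius $\lambda u^b$ corresponds to $\omega^b\nr(\lambda)$.

Until the end of \S\,\ref{walls} we assume $z\neq0,\infty$, and we put $Z=\varpi z$. Let ${\mathscr F}$ be the free $L[u^{\pm1}]$-module of the $(f_1,f_2)\in L[u^{\pm1}]\times L[u^{\pm1},E^{-1}]$ such that $f_2-\zeta^ku^\iota E^{-h}f_1$ is regular at $\pi_k$ for all $k$.

\begin{lemm}\label{kisin}
On $v(u)>p^{-n-1}$, the bundle ${\mathscr M}_z$ is the one defined by ${\mathscr F}$, with
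$$\varphi(f)=f(u^p)\begin{pmatrix}0&-Z^{-1}\\ Zu^a&0\end{pmatrix}D,\qquad D=\diag\big((E/u^{p^n})^h,\ (p/E(u^p))^h\big).$$
\end{lemm}
\begin{proof}
The element $\sigma$ exchanges the two factors of $F\otimes L$. Projection to the factor given by $F\subset L$ therefore identifies the invariants of $F[\tilde u^{\pm1}]\otimes W$ with the $\Gal(K''/K')$-invariants of $L[\tilde u^{\pm1}]\otimes_LW$, and turns $\varphi$ into $f(\tilde u)e\mapsto\varpi f(\tilde u^p)\sigma e$. A basis is ${\bf e}_1=\tilde u^{-i}e_1$, ${\bf e}_2=\tilde u^{-pi}e_2$, with $\varphi{\bf e}_1=\varpi{\bf e}_2$ and $\varphi{\bf e}_2=\varpi u^{-i}{\bf e}_1$.

On the region considered, the only modifications are at the $\pi_k$. At $\tilde u=\gamma^k\tilde\pi$ the filtration is spanned by $\gamma^{-k}(e_1+ze_2)$, hence by ${\bf e}_1+z\zeta^ku^\iota{\bf e}_2$. It remains to take coordinates in the basis $E^{-h}{\bf e}_1$, $z{\bf e}_2$.
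\end{proof}

\subsection{Recognizing the reduction}\label{recogsec}
Let $r$ be $\frac25$ or $\frac5{16}$. Since $p^n\upsilon=\frac p{p-1}$, we have $\frac3{10}<p^nr\upsilon\leq\frac12$, and so $p^{-n-1}<r\upsilon<p^{-n}<pr\upsilon$. Let $\val$ be the Gauss valuation on the circle $v(u)=r\upsilon$, divided by $\upsilon$. Thus $\val(u)=r$ and $\val(\zeta-1)=1$. A matrix is \emph{small} if all its entries have $\val>0$. As $E$ is Eisenstein with $E(0)\equiv p\bmod p^2$, and $\upsilon\leq\frac14$, we have
\begin{equation}\label{valD}\val(D-1)\geq1.\end{equation}

\begin{lemm}\label{recog}
Suppose that in some basis of ${\mathscr F}$ the matrix of $\varphi$ is $A_0(1+X)$, where $X$ is small and $A_0=\Gamma\diag(u^b,u^{b+j})$, with $\Gamma\in{\rm SL}_2(\O_L)$ and $0\leq j\leq p-2$. Then $\Vb_z\cong\omega^b\otimes\rb(j,\overline\xi)$, where $\xi=\Gamma_{11}$ if $j>0$ and $\xi={\rm Tr}\,\Gamma$ if $j=0$.
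\end{lemm}
\begin{proof}
If $j>0$ and $|\Gamma_{11}|<1$, then $\Gamma_{21}$ is a unit. In this case we absorb $\mat1{u^j\Gamma_{22}/\Gamma_{21}}01$ into $1+X$, and assume $\Gamma_{22}=0$.

Write $X=X^++X^-$, where $X^+$ collects the positive powers of $u$. The change of basis $1+X^+$ replaces $X$ by $X_1$, where
$$1+X_1=\big(1+A_0^{-1}\varphi(X^+)A_0\big)\big(1+X^-(1+X^+)^{-1}\big).$$
Applying $\varphi$ to $X^+$ gains at least $(p-1)r$, and conjugating by $A_0$ loses at most $(p-2)r$. Hence $\val(X_1-X^-)\geq\val(X^+)+\min(r,\val X)$. The iteration converges. It gives a basis of ${\mathscr M}_z$ on $r\upsilon\leq v(u)\leq pr\upsilon$ in which $X$ is small and has no positive powers of $u$.

Now $A_0(1+X)$ is invertible on $0<v(u)\leq r\upsilon$, so successive pullbacks by $\varphi$ extend the basis to $0<v(u)\leq pr\upsilon$. The coefficients of $X$ lie in the maximal ideal of $\O_L$. The basis therefore spans an \'etale lattice, and the reduction of this lattice has matrix $\overline A_0$.

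We may twist so that $b=0$; the determinant of $\overline A_0$ is then $u^j$. The case $j=0$ is clear. If $j>0$ and $\overline\xi\neq0$, an eigenvector of $\overline A_0\bmod u$ for $\overline\xi$ lifts to a solution of $\varphi(e)=\overline\xi e$. If $j>0$ and $\overline\xi=0$, the matrix is antidiagonal and its second basis vector satisfies $\varphi^2(e)=-u^je$. The result follows.
\end{proof}

If $2-p\leq j<0$, exchanging the basis vectors gives $\Vb_z\cong\omega^{b+j}\otimes\rb(-j,\overline\Gamma_{22})$.

\section{Interpolation of residues}
\subsection{A dynamical system}
\begin{lemm}\label{g}
We have $E'(0)\in p^2\Z_p$. There is $g=u+g_2u^2+g_3u^3+\cdots\in\O_F[[u]]$ with $g(\pi)=\gamma\pi$, such that $g_2$ and $g_2^2-g_3$ are units.
\end{lemm}
\begin{proof}
Since $(1+p\O_F)^{p^k}=1+p^{k+1}\O_F$, the upper breaks of $K'/F$ are $1,\dots,n$. Hence $v_\pi(\gamma^{p^k}\pi-\pi)=2+p+\dots+p^k$ for $0\leq k<n$. This gives $g$ with $g_2$ a unit. It also gives $v(E'(\pi))>1$, whence $v(E'(0))>1$, because the nonzero terms of $E'(\pi)$ have distinct valuations.

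Let $\delta(f)=f\circ g-f$. Then $\delta(u^{-1})=-g_2+(g_2^2-g_3)u+O(u^2)$. If $n=1$, evaluate at $\pi$ and take the trace to $F$. The different is $(\pi^{2p-2})$, so the ideals $(\pi)$ and $(\pi^2)$ have traces $(p)$ and $(p^2)$. Thus $(g_2^2-g_3){\rm Tr}\,\pi\equiv pg_2\bmod p^2$, and $g_2^2-g_3$ is a unit.

Let $n\geq2$, and suppose $g_2^2\equiv g_3\bmod p$. Modulo $p$, we get $\delta^{p-1}(u^{-1})=O(u^p)$, and then $\delta^p(u^{-1})=O(u^{p+2})$ since $\delta(u^p)=O(u^{2p})$. So $g^{\circ p}(u)\equiv u\bmod(p,u^{p+4})$. This contradicts $v_\pi(\gamma^p\pi-\pi)=p+2$.
\end{proof}

These two unit conditions mean that $g\bmod p$ is minimally ramified \cite[th.\,E]{LRL}: for all $k\geq0$, the Weierstrass degree of $g^{\circ p^k}(u)-u$ is $2+p+\dots+p^k$.

\begin{lemm}\label{cycles}
For $k\geq1$, the points of exact period $p^k$ of $g$ in the open unit disc form one cycle. They are the roots of an Eisenstein polynomial $E_k\in\O_F[u]$, and $E_n=E$. The multiplier of this cycle is $\lambda_k^{p^k}$, with $\lambda_k\in1+p\O_F^*$.
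\end{lemm}
\begin{proof}
The quotient $(g^{\circ p^k}-u)/(g^{\circ p^{k-1}}-u)$ lies in $\O_F[[u]]$, has constant term $p$, and has Weierstrass degree $p^k$. It is thus a unit times an Eisenstein polynomial $E_k$ of degree $p^k$, and $g^{\circ p^k}-u$ is a unit times $u^2E_1\cdots E_k$. This proves all but the last assertion.

Let $x$ be a root of $E_k$. For $0<l<p^k$ we have $p^kv(g^{\circ l}(x)-x)=2+p+\dots+p^{v(l)}$. The derivative of $u^2E_1\cdots E_k$ at $x$ therefore has valuation
$$p^{-k}\Big((2+p+\dots+p^{k-1})+\sum_{0<l<p^k}(2+p+\dots+p^{v(l)})\Big)=k+1.$$
So the multiplier, which lies in $\O_F$, belongs to $1+p^{k+1}\O_F^*$.
\end{proof}

\subsection{The universal eigenfunctional}
Pullback by $g$ on the forms $f\,u^\iota E^{-h}du$ defines an operator
$$Tf=(f\circ g)\cdot g'\cdot(g/u)^\iota\cdot\big(E/(E\circ g)\big)^h$$
on $\O_F[[u]][u^{-1}]$. Indeed, $(E\circ g)/E$ is a unit of $\O_F[[u]]$, congruent to $(g/u)^{p^n}$ modulo $p$. Since $g(\pi_k)=\pi_{k+1}$, we have $\mu\circ T=\zeta^{-1}\mu$.

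Let $\Lambda=\O_F[[w,t]]/(wt-p)$, a regular local ring, and let
$$\nu(l)=l-\big\lfloor\tfrac{l+1-a}p\big\rfloor,\qquad\text{so that}\quad\nu(l+1)-\nu(l)=1-\epsilon(l+2-a).$$
We describe a functional by its values on the $u^l$, $l\in\Z$.

\begin{prop}\label{univ}
{\rm (i)} There is a functional $\bmu$ such that $\bmu\circ T=(1+w)\bmu$ and $\bmu_l:=\bmu(u^l)\in w^{\nu(l)}\Lambda^*$ for all $l$.

{\rm (ii)} Let $\mu'$ be a linear form on $L[u]/E_k^d$ with $\mu'\circ T=(1+w')\mu'$, where $v(w')=\frac1{p^{k-1}(p-1)}$. Then $\mu'$ is a multiple of the specialization of $\bmu$ at $w=w'$.
\end{prop}
\begin{proof}
Write $T(u^l)=u^l(1+T_1u+T_2u^2+\cdots)$. Modulo $p$,
$$T_1\equiv(l+2-a)g_2,\qquad T_2\equiv(l+3-a)\big(g_3+\tfrac{l-a}2g_2^2\big).$$
With $\bmu_l=w^{\nu(l)}x_l$, the equations to be solved are
$$x_l-\sum_{k\geq1}T_k\,w^{\nu(l+k)-\nu(l)-1}x_{l+k}=0.$$
Their coefficients lie in $\Lambda$ and tend to $0$. Modulo the maximal ideal, the left side is $x_l-(l+2-a)g_2x_{l+1}$ if $p\nmid l+2-a$, and $x_l-(g_3-g_2^2)x_{l+2}$ otherwise. The edges $(l,l+1)$, resp.\ $(l,l+2)$, so obtained form a tree with vertex set $\Z$. Hence the map $\Lambda^{\Z}\to\Lambda^{\Z}\times\Lambda$, sending $(x_l)$ to the left sides and $x_0$, is bijective modulo the maximal ideal. By completeness it is bijective. The solution with $x_0=1$ consists of units, which proves (i).

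The same argument over $\O_L$, with $w=w'$ and $t=p/w'$, shows that the bounded solutions $(x_l)$ form a line. The roots of $E_k$ have valuation $p^{-k}$, so $v(\mu'(u^l))\geq lp^{-k}-O(1)$. Also $\nu(l)v(w')=lp^{-k}+O(1)$. Thus $\mu'$ gives a bounded solution.
\end{proof}

For $k,d\geq1$ let $d'=d-h$ if $k=n$, and $d'=d$ otherwise. With $\Phi_{p^k}$ the cyclotomic polynomial, put
$$\phi_{k,d}=w^{-1}\Phi_{p^k}\big((1+w)\lambda_k^{-d'}\big)\in\Lambda.$$

\begin{lemm}\label{zeros}
The $\phi_{k,d}$ are pairwise non-associate primes of $\Lambda$, each congruent to a unit times $t$ modulo $w$. Modulo $\phi_{k,d}$, the matrix $(\bmu_{l+l'})_{l,l'\in\Z}$ has rank at most $dp^k$.
\end{lemm}
\begin{proof}
The polynomial $w\phi_{k,d}$ is a unit times an Eisenstein polynomial in $w$, of degree $p^{k-1}(p-1)$. This gives the congruence, and shows that $\Lambda/\phi_{k,d}=\O_F[w']$ for a root $w'$. Here $1+w'$ is $\lambda_k^{d'}$ times a root of unity of order $p^k$, so $w'$ determines $k$ and $d$.

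The operator $T$ permutes cyclically the $p^k$ lines of $E_k^{d-1}/E_k^d$ attached to the roots of $E_k$. By the chain rule, $T^{p^k}$ acts on them by $\lambda_k^{p^kd'}$. Indeed, the powers of the multiplier coming from $f\circ g$, $g'$ and $(g/u)^\iota$ are $d-1$, $1$ and $0$; the last factor of $T$ contributes $-h$ if $k=n$ and $0$ otherwise. So $1+w'$ is an eigenvalue of $T$ on $L[u]/E_k^d$, and hence on its dual. By prop.\,\ref{univ}\,(ii), the specialization of $\bmu$ factors through this algebra, whose dimension is $dp^k$.
\end{proof}

\subsection{Behaviour along $w=0$}
Let $\K$ be the completion of the fraction field of $\Lambda$ for the $w$-adic valuation $\ord$. Its residue field is $\F_{p^2}((t))$, its value group is $\Z$, and $\ord(p)=1$.

\begin{prop}\label{laguerre}
There are $s,\kappa\in\K$, a series $H=1+\sum_{k\geq1}H_ku^k\in\K[[u]]$, and a functional $\mu^\circ$, such that $\bmu(f)=\mu^\circ(Hf)$ and
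$$(l+\kappa)\mu^\circ_{l+1}=s\mu^\circ_l,\quad\ord(s)=1,\quad\ord(l+\kappa)=\epsilon(l+2-a),\quad\ord(H_k)\geq1-\tfrac k2.$$
\end{prop}
\begin{proof}
We work with series $\sum_{l\geq l_0}f_lu^l$ such that $\ord(f_l)+\frac23l\to\infty$. On these $\bmu$ is continuous, and $T-1$ raises the Gauss valuation by $\frac23$. So $\log T$ converges, and $\bmu\circ\log T={\mathfrak l}\bmu$ with ${\mathfrak l}=\log(1+w)$.

The operator $\log T$ is the Lie derivative along the vector field $\chi\frac d{du}$, where $\chi=\sum_{k\geq1}(-1)^{k-1}\delta^k(u)/k$. That is, $(\log T)f=(\chi f)'+(\iota/u-hE'/E)\chi f$. Consequently
\begin{equation}\label{pearson}
\bmu\big(f'+(\iota/u-hE'/E-{\mathfrak l}/\chi)f\big)=0.
\end{equation}
Here division by $\chi$ is allowed. Indeed $\delta^k(u)\in u^{k+1}\O_F[[u]]$ and $v(k)\leq(k-1)/4$, so $\chi=g_2u^2(1+\sum\chi_ku^k)$ with $v(\chi_k)\geq-k/4$. Therefore
$$1/\chi=g_2^{-1}u^{-2}+{\mathfrak r}u^{-1}+\psi,\qquad{\mathfrak r}=1-g_3/g_2^2\in\O_F^*,$$
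where $\psi=\sum_{k\geq0}\psi_ku^k$ and $v(\psi_k)\geq-(k+2)/4$.

Let $G=\exp(-{\mathfrak l}\int_0^u\psi)=\sum G_ku^k$. From $G'=-{\mathfrak l}\psi G$ we get by induction $\ord(k!\,G_k)\geq(3-k)/4$ for $k\geq1$. As $v(k!)\leq(k-1)/4$, this gives $\ord(G_k)\geq1-k/2$. The series with constant term $1$ satisfying this bound form a group, which contains $E/E(0)$ by lemma \ref{g}. So $H=(E/E(0))^{-h}G$ satisfies it.

Put $\mu^\circ(f)=\bmu(H^{-1}f)$. Formula \eqref{pearson} for $f=u^{l+2}H^{-1}$ is the stated recursion, with $s={\mathfrak l}/g_2$ and $\kappa=\iota+2-{\mathfrak r}{\mathfrak l}$. If $p\mid l+2-a$, the residue of $(l+\kappa)/w$ lies in $-{\mathfrak r}+\F_pt$, and is not zero.
\end{proof}

\section{Hankel determinants}
\subsection{Averages of symmetric functions}
For a symmetric function $S$ of $u_1,\dots,u_m$, put
$$\Delta_{m,c}[S]=\frac1{m!}\,\mu^{\otimes m}\Big(S\prod_{k<l}(u_k-u_l)^2\prod_ku_k^c\Big),\qquad\langle S\rangle_{m,c}=\frac{\Delta_{m,c}[S]}{\Delta_{m,c}[1]}.$$
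The Schur functions $S_\lambda$, for $\lambda_1\geq\dots\geq\lambda_m$ in $\Z$, are a $\Z$-basis of the symmetric Laurent polynomials. Expanding the two alternants gives
\begin{equation}\label{andreief}
\Delta_{m,c}[S_\lambda]=\det\big(\mu(u^{c+\lambda_k+2m-k-l})\big)_{1\leq k,l\leq m}.
\end{equation}
In particular $\Delta_{m,c}[1]=\Delta_{m,c}$. For $\mu^\circ$ we write $\Delta^\circ$ and $\langle\ \rangle^\circ$. For $\bmu$ we write $\bDelta$ and, until \S\,\ref{spec}, $\langle\ \rangle$.

\begin{lemm}\label{averages}
Let $j=j(m,c)$.

{\rm (i)} $\Delta^\circ_{m,c}=\pm\prod_{k<m}k!\,s^{-k}\mu^\circ_{c+m-1+k}$, and $\ord(\bDelta_{m,c}/\Delta^\circ_{m,c}-1)>0$.

{\rm (ii)} Let $S\in\Z[u_1,\dots,u_m]$ be symmetric and homogeneous of degree $k\geq1$. Then $\ord\langle S\rangle\geq\lceil k/2\rceil$, unless $k=1$, $p\mid j$ and $p\nmid m$; in that case $\ord\langle S\rangle\geq0$. In all cases $\ord\langle S(u_1^{-1},\dots,u_m^{-1})\rangle\geq-k$.

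{\rm (iii)} $\ord\langle S_{(1,1)}\rangle\geq2$ if $p\mid j+1$, and $\ord\langle S_{(2)}\rangle\geq2$ if $p\mid j-1$.
\end{lemm}
\begin{proof}
For $0\leq k<m$, the quotient $\mu^\circ_{l+m-1-k}/\mu^\circ_{l+m-1}$ is $s^{-k}$ times a monic polynomial of degree $k$ in $l$. So for $\mu^\circ$ the determinant \eqref{andreief} reduces to a Vandermonde determinant. This gives the formula for $\Delta^\circ_{m,c}$ and, by Weyl's dimension formula,
$$\langle S_\lambda\rangle^\circ=S_\lambda(1,\dots,1)\prod_{k=1}^m\frac{\mu^\circ_{c+2m-1-k+\lambda_k}}{\mu^\circ_{c+2m-1-k}}.$$
Let $\lambda^+$ be the partition formed by the positive $\lambda_k$. Call its box in row $k$ and column $l$ \emph{bad} if $p\mid j+l-k$. By prop.\,\ref{laguerre},
$$\ord\langle S_\lambda\rangle^\circ\geq\sum\lambda_k-\#\{\text{bad boxes}\}.$$

If $|\lambda^+|\geq2$, at most half of the boxes are bad. To see this, send a bad box to its left neighbour, or to its upper neighbour if it is in the first column. Send the corner, if it is bad, to its right neighbour if there is one, and otherwise to its lower neighbour. This map is injective and its values are not bad. Since also $S_{(1)}(1,\dots,1)=m$, statements (ii) and (iii) hold for $\langle\ \rangle^\circ$.

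Write $\prod H(u_k)=1+\sum_{d\geq1}{\mathscr H}_d$, with ${\mathscr H}_d$ homogeneous of degree $d$. Its coefficients have order $\geq1-d/2$, and
$$\bDelta_{m,c}[S]/\Delta^\circ_{m,c}=\langle S\rangle^\circ+\sum_{d\geq1}\langle S{\mathscr H}_d\rangle^\circ.$$
For $S=1$ each term of the sum has positive order, which proves (i). For $S$ of degree $k\geq1$ each term has order $\geq1-\frac d2+\frac{k+d}2=1+\frac k2$. For $S(u_1^{-1},\dots,u_m^{-1})$, the $S_\lambda$ occurring in the $d$-th term have $\sum\lambda_l=d-k$ and $|\lambda^+|\leq d$. That term thus has order $\geq1-\frac d2+d-k-\max(1,\frac d2)>-k$. This proves (ii) and (iii).
\end{proof}

\subsection{Factorization}
For $m\geq1$ put $[m]=\prod_{k=1}^{v(m)}w\phi_{k,m/p^k}$, and put $[m]!=[1]\cdots[m]$, with $[0]!=1$.

\begin{theo}\label{factor}
For all $m\geq0$ and $c\in\Z$,
$$\bDelta_{m,c}\in\Lambda^*\cdot\prod_{0\leq k<m}[k]!\ w^{-k}\,\bmu_{c+m-1+k}.$$
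Moreover $\langle S\rangle_{m,c}\in\Lambda[w^{-1}]$ for every symmetric Laurent polynomial $S$ over $\Z$.
\end{theo}
\begin{proof}
Over a discrete valuation ring, the valuation of a determinant is at least the corank of the reduced matrix. By \eqref{andreief} and lemma \ref{zeros}, $\bDelta_{m,c}[S]$ is therefore divisible by $\phi_{k,d}^{\,m-dp^k}$ whenever $dp^k<m$. In the factorial ring $\Lambda[w^{-1}]$ it is then divisible by $\prod_{0<l<m}[l]^{m-l}=\prod_{k<m}[k]!$.

So the quotient $X$ of $\bDelta_{m,c}$ by the displayed product lies in $\Lambda[w^{-1}]$. Apply lemma \ref{averages}\,(i), both for $m$ and for $1$. It shows that $X$ is, up to a principal unit of $\K$, equal to $\pm\prod_{k<m}(k!/[k]!)(w/s)^k$. By lemma \ref{zeros}, each $p/(w\phi_{k,d})$ has order $0$ and residue in $\F_{p^2}[[t]]^*$; the same is true of $w/s$. Hence $X\in\Lambda$ and $X$ is a unit modulo $w$. This proves the first assertion, and the second follows from the divisibility above.
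\end{proof}

Thus every bound $\ord\langle S\rangle\geq k$ of lemma \ref{averages} means that $\langle S\rangle\in w^k\Lambda$, and can be specialized.

\subsection{Specialization}\label{spec}
From now on $w=\zeta^{-1}-1$. By prop.\,\ref{univ}\,(ii), $\mu={\mathfrak g}\bmu$ for some ${\mathfrak g}\in L^*$. The valuation of $w\phi_{k,d}$ is $p^{k-1}(p-1)\upsilon$ if $k<n$, and $1$ if $k>n$. For $k=n$ it is $n+1+v(h-d)-\frac1{p-1}$, by lemma \ref{cycles}. Therefore
\begin{equation}\label{vm}
[N]=0,\qquad v([m])=\ell_m-\upsilon\quad(0<m<N).
\end{equation}
In particular $\Delta_{m,c}\neq0$ for $0\leq m\leq N$, and $\Delta_{N+1,c}[S]=0$. Write $\sim$ for equality up to a unit of $\O_L$. Th.\,\ref{factor} gives
\begin{equation}\label{ratios}
\frac{\Delta_{m,c+1}}{\Delta_{m,c}}\sim w^{\nu(c+2m-1)-\nu(c+m-1)},\qquad
\frac{\Delta_{m+1,c-1}}{\Delta_{m,c}}\sim{\mathfrak g}\,[m]!\,w^{\nu(c+2m-1)-m}.
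\end{equation}

\begin{coro}\label{radii}
Formula \eqref{vzm} holds. For $0<m<N$, the difference $v(z_{m-1})-v(z_m)$ is $\ell_m-2\upsilon$ if $j_m=0$, is $\ell_m-\upsilon$ if $j_m\in\{1,p\}$, and is $\ell_m$ otherwise.
\end{coro}
\begin{proof}
The residue pairing on $L[u]/E^h$ has determinant $\pm1$ in the basis of monomials. So $\pm\Delta_{N,0}$ is the norm of the element equal to $\zeta^ku^\iota$ near $\pi_k$, and $v(\Delta_{N,0})=h\iota$.

We compare this with th.\,\ref{factor}. Since $\ell_m=\ell_{N-m}$, the mean of the $v([k]!)$, $0\leq k<N$, is $\frac12v([N-1]!)$. The mean of $\nu(N-1+k)-k=N-1-\lfloor\frac{k+i}p\rfloor$ is $N-\frac12-\frac ip-\frac N{2p}$. Using $h=\upsilon N(1-\frac1p)$, we find
$$v(\varpi{\mathfrak g})=\frac{2i\upsilon}{p+1}-\frac12\sum_{0<l<N}\ell_l.$$
Finally, $\nu(c_m+2m-1)=2m-1-\lfloor\frac{2m-a}{p+1}\rfloor-\lfloor\frac{2m+1-a}{p+1}\rfloor$. Substituting in \eqref{ratios} and \eqref{zm} gives \eqref{vzm}, and the differences follow.
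\end{proof}

For $0\leq m\leq N$, define rational functions of $u$ by
\begin{align*}
P_{m,c}&=\big\langle\textstyle\prod(1-u_k/u)\big\rangle_{m,c},&Q_{m,c}&=\big\langle\textstyle\prod(1-u_k/u)^{-1}\big\rangle_{m,c},\\
P^0_{m,c}&=\big\langle\textstyle\prod(1-u/u_k)\big\rangle_{m,c},&Q^0_{m,c}&=\big\langle\textstyle\prod(1-u/u_k)^{-1}\big\rangle_{m,c}.
\end{align*}
The expansions of the first two at $\infty$ converge for $v(u)<p^{-n}$. Those of the last two at $0$ converge for $v(u)>p^{-n}$. With $r$ and $\val$ as in \S\,\ref{recogsec}, lemma \ref{averages} gives the following.

\begin{coro}\label{PQ}
{\rm (i)} $P_{m,c}-1$ and $Q_{m,c}-1$ have $\val\geq1-2r$. If $p\mid j(m,c)$ and $p\nmid m$, one must first remove the term in $u^{-1}$, whose coefficient is integral.

{\rm (ii)} $P^0_{m,c}(u^p)-1$ and $Q^0_{m,c}(u^p)-1$ have $\val\geq pr-1$.

{\rm (iii)} Let $r=\frac5{16}$. Then $\val(P_{m,c}-1)>\frac12$ if $p\mid j(m,c)+1$, and $\val(Q_{m,c}-1)>\frac12$ if $p\mid j(m,c)-1$.
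\end{coro}

\section{Reduction on the walls}\label{walls}
\subsection{Pad\'e bases}\label{pade}
Put $\Psi_{-1,c}=(0,1)$ and, for $0\leq m\leq N$,
$$\Psi_{m,c}=\Big(u^c\Delta_{m,c}\big[\textstyle\prod(u-u_k)\big],\ \Delta_{m+1,c}\big[\textstyle\prod(u-u_k)^{-1}\big]\Big).$$
This is an element $(f_1,f_2)$ of ${\mathscr F}$. Indeed, symmetrizing and using partial fractions shows that $f_2(u)$ is the value of $\mu$ on $u_0\mapsto f_1(u_0)/(u-u_0)$. This value is the sum of the principal parts of the $\zeta^ku^\iota E^{-h}f_1$ at the $\pi_k$. By definition,
\begin{equation}\label{Psi}
\begin{aligned}
\Psi_{m,c}&=\big(u^{c+m}\Delta_{m,c}P_{m,c},\ u^{-m-1}\Delta_{m+1,c}Q_{m+1,c}\big)\\
&=(-1)^m\big(u^c\Delta_{m,c+1}P^0_{m,c+1},\ -\Delta_{m+1,c-1}Q^0_{m+1,c-1}\big).
\end{aligned}
\end{equation}
Terms containing a determinant of size $-1$ or $N+1$ are zero, here and below.

Fix $0\leq m\leq N$ and $c\in\Z$; we call $(m,c)$ a \emph{chart}. Put $j=j(m,c)$, $b=a-c-m$, $\Delta=\Delta_{m,c}$, and
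$$\alpha=\frac{\Delta_{m,c+1}}\Delta,\quad\alpha'=\frac{\Delta_{m,c-1}}\Delta,\quad\beta=\frac{\Delta_{m+1,c-1}}\Delta,\quad\beta'=\frac{\Delta_{m-1,c+1}}\Delta.$$
Define $Y$, $Y^\infty$ and $Y^0$ by
$$Y=\frac1\Delta\begin{pmatrix}\Psi_{m,c}\\ \Psi_{m-1,c}\end{pmatrix}=Y^\infty\diag(u^{c+m},u^{-m}),\qquad
\frac{(-1)^m}\Delta\begin{pmatrix}u\Psi_{m,c-1}\\ \Psi_{m-1,c+1}\end{pmatrix}=Y^0\diag(u^c,1).$$
By \eqref{Psi}, $Y^\infty(\infty)=1$ and $Y^0(0)=1$.

\begin{lemm}\label{basis}
The rows of $Y$ are a basis of ${\mathscr F}$, and $\det Y^\infty=1$. Moreover
$$Y^0\diag(u^c,1)=(-1)^m\begin{pmatrix}\alpha'&\beta\\ \beta'&\alpha\end{pmatrix}Y,\qquad\alpha\alpha'-\beta\beta'=1.$$
\end{lemm}
\begin{proof}
The determinant identifies $\wedge^2{\mathscr F}$ with $L[u^{\pm1}]$. The Laurent polynomial $\det Y$ is equivalent to $u^c$ at $\infty$ and is $O(u^c)$ at $0$, so it is $u^c$. The matrix $Y^0\diag(u^c,1)Y^{-1}$ then has entries in $L[u^{\pm1}]$. By \eqref{Psi} they are regular at $0$ and $\infty$, hence constant. One reads off this matrix at $\infty$, and its determinant at $0$.
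\end{proof}

\subsection{The matrix of Frobenius}
Let $\Theta=\mat0{-Z^{-1}u^{b+j}}{Zu^b}0$ and $B=\Theta^{-1}Y^0(u^p)\Theta$. We multiply the first row of $Y$ by a scalar $\tau\in L^*$, to be chosen. This conjugates $B$ and $Y^\infty$ by $\diag(\tau,1)$, and we keep the same names for the conjugates. By lemmas \ref{kisin} and \ref{basis}, the matrix of $\varphi$ is
\begin{equation}\label{frob}
A=\Gamma\diag(u^b,u^{b+j})\cdot B\,D\,(Y^\infty)^{-1},
\end{equation}
$$\Gamma=\begin{pmatrix}x&y\\ y'&x'\end{pmatrix}=(-1)^m\begin{pmatrix}-\beta Z&-\tau\alpha/Z\\ \alpha'Z/\tau&\beta'/Z\end{pmatrix}\in{\rm SL}_2(L).$$
By \eqref{zm},
\begin{equation}\label{xx}
x=z/z_m\ \text{ if $0\leq j\leq p$},\qquad x'=z_{m-1}/z\ \text{ if $1-p\leq j\leq1$}.
\end{equation}
From \eqref{ratios} we get $xx'\sim[m]\,w^{-\epsilon(j)}$, where $[0]=0$, and
\begin{align*}
\Delta_{m+1,c}/\Delta&\sim\alpha\beta\,w^{1-\epsilon(j+1)},&\Delta_{m-1,c}/\Delta&\sim\alpha'\beta'\,w^{1-\epsilon(j-1)},\\
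\Delta_{m+1,c-2}/\Delta&\sim\alpha'\beta\,w^{\epsilon(j)-1},&\Delta_{m-1,c+2}/\Delta&\sim\alpha\beta'\,w^{\epsilon(j)-1}.
\end{align*}
Combine these with \eqref{Psi} and cor.\,\ref{PQ}\,(ii). The diagonal entries of $Y^\infty$ are $P_{m,c}$ and $Q_{m,c}$, and
\begin{equation}\label{est}
\begin{gathered}
Y^\infty_{12}\sim xy\,w^{1-\epsilon(j+1)}u^{-1}Q_{m+1,c},\qquad Y^\infty_{21}\sim x'y'\,w^{1-\epsilon(j-1)}u^{-1}P_{m-1,c},\\
\val(B_{11}-1),\ \val(B_{22}-1)\geq pr-1,\\
\val(B_{12})\geq\val(x'y)+\epsilon(j)-1+(p+j)r,\\
\val(B_{21})\geq\val(xy')+\epsilon(j)-1+(p-j)r.
\end{gathered}
\end{equation}
These estimates are unchanged if we exchange the two basis vectors and $(x,y,j)$ with $(x',y',-j)$. Each statement for $j>0$ therefore has a \emph{mirror} for $j<0$.

\subsection{The case $|j|\geq2$}
\begin{prop}\label{generic}
Suppose either that $2\leq j\leq\frac{p-1}2$ and $0\leq\varepsilon<\frac15$, or that $j=\frac{p+1}2$ and $\varepsilon=\frac12$. If $\val(x)\geq\varepsilon$ and $\val(x')\geq-\varepsilon$, then $\Vb_z\cong\omega^b\otimes\rb(j,\overline x)$.
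\end{prop}
\begin{proof}
Take $r=\frac25$, and $\tau$ such that $y'=1$. Then $y=xx'-1$ is integral, and none of $j$, $j\pm1$ is divisible by $p$.

By cor.\,\ref{PQ}\,(i) and \eqref{est}, the diagonal of $Y^\infty-1$ and the entry $Y^\infty_{12}$ have $\val\geq1-2r$. The entry $Y^\infty_{21}$ has $\val\geq1-\varepsilon-2r$ if $j=2$, and $\val\geq1-\varepsilon-r$ if $j\geq3$. Also $\val(B_{12})\geq7r-1-\varepsilon$ and $\val(B_{21})\geq(p-j)r-1+\varepsilon$. All these bounds are positive; for the last, $p-j\geq3$ in the first case and $p-j\geq2$ in the second. Finally
$$\Gamma\diag(1,u^j)=\mat x{-1}10\diag(1,u^j)\mat1{x'u^j}01,$$
and $\val(x'u^j)\geq2r-\varepsilon>0$. We conclude by \eqref{valD}, \eqref{frob} and lemma \ref{recog}.
\end{proof}

\begin{coro}\label{test}
{\rm (i)} Th.\,\ref{main}\,(i) holds if $2\leq j_m\leq p-3$.

{\rm (ii)} If $0\leq m\leq N$ and $2\leq j_m\leq p-1$, there is $z\in\Omega_m$ with $\Vb_z\cong\omega^{b_m}\otimes\ind(\omega_2^{j_m})$.
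\end{coro}
\begin{proof}
In the charts used here, $xx'$ is integral. For (i) take $\varepsilon=0$. If $j_m\leq\frac{p-1}2$, use the chart $(m,c_m)$. Otherwise use the mirror statement in the chart $(m+1,c_m-1)$, where $j=j_m+1-p$, $b=b_m$ and $x'=z_m/z$.

For (ii), if $j_m\leq\frac{p+1}2$, use $(m,c_m)$ with $\varepsilon=\frac1{10}$ or $\frac12$. Choose $z$ with $\val(z/z_m)=\varepsilon$, or near $\infty$ if $m=N$. It lies in $\Omega_m$ by cor.\,\ref{radii}, as $\ell_m\geq\upsilon$. If $j_m>\frac{p+1}2$, use the mirror statement in $(m,c_m-1)$, where $j=j_m-p-1$ and $b=b_m+1$. Choose $z$ with $\val(z_{m-1}/z)=\frac1{10}$, or near $0$ if $m=0$.
\end{proof}

\subsection{The case $|j|=1$}
\begin{prop}\label{one}
Th.\,\ref{main}\,(i) holds if $j_m=1$ and $z\neq0,\infty$.
\end{prop}
\begin{proof}
Take $r=\frac5{16}$. By cor.\,\ref{radii}, $|z_{m-2}|\leq|z_{m-1}|\leq|z_m|$, so ${\mathscr W}_m=\{|z_{m-2}|\leq|z|\leq|z_m|\}$.

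Suppose that $m\leq N$ and $|z_{m-1}|\leq|z|\leq|z_m|$. In the chart $(m,c_m)$, with $y'=1$, the matrix $\Gamma$ is integral. We have $Y^\infty_{21}=qu^{-1}P_{m-1,c}$ with $q\sim x'$. Put $U=\mat10{q/u}1$. Then
$$Y^\infty U^{-1}=\begin{pmatrix}P_{m,c}-qu^{-1}Y^\infty_{12}&Y^\infty_{12}\\ qu^{-1}(P_{m-1,c}-Q_{m,c})&Q_{m,c}\end{pmatrix},$$
so $\val(Y^\infty U^{-1}-1)\geq1-3r>0$. By \eqref{est} and \eqref{valD}, $UBU^{-1}-1$ has $\val\geq(p-1)r-1>0$, and $UDU^{-1}-1$ has $\val\geq1-r$. Hence lemma \ref{recog} applies with
$$A_0=\Gamma\diag(u^b,u^{b+1})U^{-1}=\Gamma\mat10{-q}1\diag(u^b,u^{b+1}).$$
It gives $\Vb_z\cong\omega^{b_m}\otimes\rb(1,\overline\xi)$, where $\xi=x-qy=z/z_m+z'/z$. The constant $z'$ does not depend on $z$, and $|z'|\leq|z_{m-1}|$.

Suppose that $m\geq1$ and $|z_{m-2}|\leq|z|\leq|z_{m-1}|$. In the chart $(m-1,c_m)$ we have $j=-1$, $b=b_m+1$ and $x'=z_{m-2}/z$; also $x\sim z/z_{m-1}$ by \eqref{ratios}. The mirror argument gives the same formula for $\Vb_z$, with $\xi=z/z''+z_{m-2}/z$ and $|z''|\geq|z_{m-1}|$.

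If $m=0$ then $z'=0$, and if $m=N+1$ then $z''=\infty$; in these cases we are done. Otherwise both formulas hold on the circle $|z|=|z_{m-1}|$. As $\Vb_z$ determines $\overline\xi$, the two Laurent polynomials in $z/z_{m-1}$ have the same reduction. So we may replace $z'$ by $z_{m-2}$, and $z''$ by $z_m$.
\end{proof}

\subsection{The case $j=0$}
\begin{prop}\label{zero}
Th.\,\ref{main}\,(i) holds if $j_m=0$ and $z\neq0,\infty$.
\end{prop}
\begin{proof}
Take $r=\frac5{16}$ and the chart $(m,c_m)$. By \eqref{xx}, ${\rm Tr}\,\Gamma=\xi_m(z)$, which is integral by hypothesis.

If $p\mid m$, then $|xx'|<1$ by \eqref{vm}. So $x$ and $x'$ are integral, and we may take $y$ and $y'$ to be units. Then $B-1$ and $Y^\infty-1$ are small by \eqref{est} and cor.\,\ref{PQ}\,(i), and lemma \ref{recog} applies.

If $p\nmid m$, then $\val(xx')=-1$. We choose $\tau$ so that all four entries of $\Gamma$ have $\val=-\frac12$. Let ${\mathscr L}_0=\O_L^2$, let ${\bf v}=(x',-y)$, and let
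$${\mathscr L}={\mathscr L}_0+{\mathscr L}_0\Gamma^{-1}={\mathscr L}_0+\O_L{\bf v}.$$
This lattice is stable under $\Gamma$ by Cayley--Hamilton. By lemma \ref{recog}, it suffices to show that $B-1$, $D-1$ and $Y^\infty-1$ are small in a basis of ${\mathscr L}$. For the first two this holds because they have $\val>\frac12$, while $w^{1/2}{\mathscr L}\subset{\mathscr L}_0$.

The second row of the identity in lemma \ref{basis} reads
$${\bf v}Y^\infty=(x'P_{m-1,c+1},\ -yQ_{m,c+1}).$$
By cor.\,\ref{PQ}\,(iii), ${\bf v}(Y^\infty-1)$ is small. Now write $Y^\infty=1+Y_1u^{-1}+Y_{\geq2}$. By \eqref{est} and cor.\,\ref{PQ}\,(i), $Y_1$ is integral and $\val(Y_{\geq2})\geq1-3r>0$. The coefficients of $u^{-1}$ in $P_{m-1,c+1}$ and $Q_{m,c+1}$ are divisible by $w$ (lemma \ref{averages}\,(ii)). So the primitive vector $w^{1/2}{\bf v}$ of ${\mathscr L}_0$ is killed by $Y_1$ modulo $w$. Moreover ${\rm Tr}\,Y_1=0$, since $\det Y^\infty=1$. It follows that
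$${\mathscr L}_0Y_1\subset\O_Lw^{1/2}{\bf v}+w{\mathscr L}_0\subset w^{1/2}{\mathscr L}.$$
As $r<\frac12$, the matrix $Y^\infty-1$ sends every generator of ${\mathscr L}$ to a vector which is small with respect to ${\mathscr L}$.
\end{proof}

\section{Kisin rings}
\subsection{Components and multiplicities}
A \emph{connected standard} subset of $\PP(\Qbar_p)$ is the complement of finitely many disjoint closed discs. A \emph{standard} subset is a finite disjoint union of these, which are its components. We use two known results.

{\bf (A)} (\cite[th.\,0.1 and \S\,5.3]{CDN}; see also \cite{Roz}.) For every $\rb$, the set $U_{\rb}$ is standard. Its ring of bounded functions $R_{\rb}$ is the reduced quotient of the pseudo-deformation ring of $\rb$, with $p$ inverted, whose points are the $V_z$, $z\in U_{\rb}$.

{\bf (B)} (The Breuil--M\'ezard formula, \cite{Kis2} and \cite[th.\,1.1]{Pas}.) Let $\chi_1=\omega^{b+j}\nr(\lambda^{-1})$ and $\chi_2=\omega^b\nr(\lambda)$, with $\chi_1\chi_2=\omega^a$, $2\leq j\leq p-1$ and $\chi_1/\chi_2\neq1,\omega^{\pm1}$. Consider the non-split extension of $\chi_2$ by $\chi_1$. Let $R^+$ be its potentially crystalline deformation ring, with the weights, inertial type and determinant of the $V_z$. It is reduced, $\O_L$-flat, and zero or purely of dimension $2$. The multiplicity of its special fibre is the multiplicity $d(j,b)$ of $\Sym^{j-1}\otimes\det^b$ in the reduction of $\sigma_M\otimes\Sym^{h-1}$. Here $\sigma_M$ is the representation of ${\rm GL}_2(\Z_p)$ attached to the inertial type of the $V_z$.

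\begin{lemm}\label{bound}
In the situation of {\rm (B)}, $U_{\chi_1\oplus\chi_2}$ has at most $d(j,b)$ components.
\end{lemm}
\begin{proof}
Let $\rb=\chi_1\oplus\chi_2$. Since $W\cong W\otimes\nr(-1)$, every point of $R^+[\frac1p]$ is a $V_z$. The trace therefore gives a map $R_{\rb}\to R^+[\frac1p]$. Each $V_z$ is absolutely irreducible, so by Ribet's lemma this map is surjective on maximal spectra. For $L$ large, the number of components of $U_{\rb}$ is thus at most the number of minimal primes of $R^+$, which is at most $d(j,b)$.
\end{proof}

\begin{lemm}\label{serre}
For $2\leq j\leq p-1$, $d(j,b)$ is the number of $m\in[0,N-1]$ such that $j_m\neq p$ and $\{b_m,b_m+j_m\}=\{b,b+j\}$ modulo $p-1$.
\end{lemm}
\begin{proof}
Put $\Sym^{-1}=0$ and $\Sym^{-2}=-\det^{-1}$. It suffices to prove that, in the Grothendieck group modulo $p$,
$$\sigma_M\otimes\Sym^{h-1}=\sum_{0\leq m<N}\big(\Sym^{j_m-1}\otimes{\det}^{b_m}+\Sym^{p-2-j_m}\otimes{\det}^{b_m+j_m}\big).$$
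We compare Brauer characters.

By \cite[\S\,19]{BH} and Henniart's appendix to \cite{BM}, $\sigma_M$ is induced from a representation of $\O_F^*\big(1+p^{\lfloor(n+1)/2\rfloor}{\rm M}_2(\Z_p)\big)$. This representation has dimension $1$ if $n$ is odd and $p$ if $n$ is even. Its trace at a root of unity $x\in F\setminus\Q_p$ is $(-1)^{n+1}x^{-i}$, for a suitable embedding of $F$. So $\sigma_M$ has character $(p-1)p^nx^{-i}$ at a scalar root of unity $x$, character $0$ at split regular elements, and character $(-1)^{n+1}(x^{-i}+x^{-pi})$ at non-split ones.

Each term on the right has dimension $p-1$ and central character $x^{a-1}=x^{h-1-i}$, and vanishes at split regular elements. At a non-split $x$, the $m$-th term has character $(f_m-f_{m+1})/(x^p-x)$, where $f_m=x^{a+(p-1)m}-x^{p(a+(p-1)m)}$. The sum telescopes to
$$(x^{-i}+x^{-pi})\frac{x^N-x^{pN}}{x^p-x}=(-1)^{n+1}(x^{-i}+x^{-pi})\frac{x^{ph}-x^h}{x^p-x}.\qedhere$$
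\end{proof}

\subsection{Between the walls}\label{end}
\begin{lemm}\label{geom}
The walls are pairwise disjoint. Their complement is covered by the $\Omega_m$ with $2\leq j_m\leq p-1$. Such an $\Omega_m$ meets only walls ${\mathscr W}_l$ with $j_l=0$, and the part $\Omega_m^\circ$ of $\Omega_m$ outside the walls is connected standard.
\end{lemm}
\begin{proof}
Call $m$ exceptional if $j_m=0$ and $p\nmid m$. By cor.\,\ref{radii}, $|z_{m-1}|\leq|z_m|$ if $m$ is not exceptional, and $v(z_{m-1}/z_m)\geq\upsilon$ if $2\leq j_m\leq p-1$. A non-exceptional wall is thus the closed annulus, possibly a circle or a disc, bounded by the $|z_l|$ occurring in $\xi_m$.

If $m$ is exceptional, $v(z_{m-1}/z_m)=-\upsilon$, and so $|z_{m-2}|\leq|z_m|<|z_{m-1}|\leq|z_{m+1}|$. Then $\Omega_{m-1}\cup\Omega_{m+1}$ is the whole open region between the radii $|z_{m-2}|$ and $|z_{m+1}|$. The wall ${\mathscr W}_m$ consists of the two closed discs of radius $|z_m|$ centred at $\pm\sqrt{-z_{m-1}z_m}$, and these lie in $\Omega_{m-1}\cap\Omega_{m+1}$. Since $j_{m+1}\equiv j_m+2\bmod p+1$, the lemma follows by listing these regions in order of increasing radius.
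\end{proof}

\begin{proof}[Proof of th.\,\ref{main}]
Part (i) is cor.\,\ref{test}\,(i) together with prop.\,\ref{one} and \ref{zero}. It extends to $z=0,\infty$ because the $U_{\rb}$ are open.

For (ii), we first show that $U_{\rb}$ is contained in the union of the walls for all but finitely many $\rb$. All the $\Vb_z$ have determinant $\omega^a$. Discarding finitely many $\rb$, we may therefore assume $\rb=\chi_1\oplus\chi_2$ as in (B); if $j=1$, exchange the two characters.

The rational function $\xi_m$ has degree $1$ or $2$, namely the number of $z_l$, $0\leq l<N$, that occur in it. Each such $l$ with $j_l\neq p$ occurs in exactly one $\xi_m$, and then $\{b_l,b_l+j_l\}=\{b_m,b_m+j_m\}$ modulo $p-1$. The preimage under $\xi_m$ of all but finitely many residue classes is a disjoint union of $\deg\xi_m$ open discs. By (i) and lemmas \ref{serre} and \ref{geom}, after discarding finitely many more $\rb$, we find $d(j,b)$ disjoint open discs in $U_{\rb}$, all on the walls.

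Each of these discs is a component of $U_{\rb}$. Indeed, a larger connected standard set would contain almost all the residue discs attached to its boundary point, and on those $\Vb_z$ takes infinitely many values. By lemma \ref{bound} there is no other component. This proves the claim.

It follows that $\Omega_m^\circ$ is covered by finitely many of the $U_{\rb}$. These are disjoint and standard by (A). A Boolean combination of discs with no $\Qbar_p$-point is empty in the Berkovich line. We thus have a covering of the connected Berkovich space of $\Omega_m^\circ$ by disjoint open sets, so $\Vb_z$ is constant on $\Omega_m^\circ$. The point given by cor.\,\ref{test}\,(ii) has irreducible reduction, so it lies on no wall with $j_l=0$. It therefore belongs to $\Omega_m^\circ$, and gives the constant value.
\end{proof}

\begin{proof}[Proof of th.\,\ref{rings}]
The only irreducible reductions on the walls are twists of $\ind(\omega_2)$. In case (i), $U_{\rb}$ is therefore the union of the stated $\Omega_m$, which all have $3\leq j_m\leq p-2$. These meet no wall. By cor.\,\ref{radii} they are annuli of modulus $\ell_m$, or discs if $m=0,N$. In case (ii), each stated $m$ contributes one residue disc of the circle ${\mathscr W}_m$. We conclude by (A).

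For (iii), the preimage of a residue class under $\xi_m$ is one disc, two discs, or an annulus. By the proof of lemma \ref{geom}, the components of the complement of the walls are discs, annuli, and the sets $(\Omega_{m-1}\cup\Omega_{m+1})\setminus{\mathscr W}_m$ for exceptional $m$. The last are complements of three or four closed discs, and on them the reduction is a twist of $\ind(\omega_2^2)$.
\end{proof}

We end with an integral consequence, whose principal series analogue is due to An \cite{An}.

\begin{coro}
In the situation of {\rm (B)}, suppose that $2\leq j\leq p-3$ and that $L$ is large. Then $R^+$ has exactly $d(j,b)$ minimal primes ${\mathfrak p}$, and $R^+/{\mathfrak p}\cong\O_L[[X]]$ for each of them.
\end{coro}
\begin{proof}
By th.\,\ref{rings}\,(ii) and lemma \ref{serre}, the inequalities in the proof of lemma \ref{bound} are equalities. So the special fibre of each $R^+/{\mathfrak p}$ has multiplicity $1$. The complete local domain $R^+/{\mathfrak p}$ then has multiplicity $1$, and is regular by Nagata's theorem. A uniformizer of $L$ is a regular parameter, again because the special fibre has multiplicity $1$.
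\end{proof}

\begin{thebibliography}{99}
\bibitem{An} J. An, \emph{Irreducible components of crystabelline deformation rings: the wildly ramified case}, arXiv:2610.16225.
\bibitem{BL} J. Bergdall, B. Levin, \emph{Reductions of some two-dimensional crystalline representations via Kisin modules}, arXiv:1908.09036.
\bibitem{BLL} J. Bergdall, B. Levin, T. Liu, \emph{Reductions of $2$-dimensional semi-stable representations with large $\mathcal L$-invariant}, arXiv:2006.16294.
\bibitem{BP} J. Bergdall, R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, IMRN (2019).
\bibitem{BLZ} L. Berger, H. Li, H. J. Zhu, \emph{Construction of some families of $2$-dimensional crystalline representations}, Math. Ann. 329 (2004).
\bibitem{BM} C. Breuil, A. M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de ${\rm GL}_2(\Z_p)$ et de $\Gal(\Qbar_p/\Q_p)$ en $\ell=p$}, with an appendix by G. Henniart, Duke Math. J. 115 (2002).
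\bibitem{BKO} A. Burungale, S. Kobayashi, K. Ota, \emph{The $p$-adic valuation of local resolvents, generalized Gauss sums and anticyclotomic Hecke $L$-values of imaginary quadratic fields at inert primes}.
\bibitem{BH} C. Bushnell, G. Henniart, \emph{The local Langlands conjecture for ${\rm GL}(2)$}, Grundlehren 335, Springer, 2006.
\bibitem{CG} A. Chitrao, E. Ghate, \emph{Reduction mod $p$ of semi-stable representations of some super-Breuil weights}, arXiv:2604.16867.
\bibitem{CDN} P. Colmez, G. Dospinescu, W. Nizio{\l}, \emph{Correspondance de Langlands locale $p$-adique et anneaux de Kisin}, Acta Arith. 208 (2023).
\bibitem{CDN2} P. Colmez, G. Dospinescu, W. Nizio{\l}, \emph{Factorisation de la cohomologie \'etale $p$-adique de la tour de Drinfeld}, Forum Math. Pi 11 (2023).
\bibitem{FIK} A. Fokas, A. Its, A. Kitaev, \emph{The isomonodromy approach to matrix models in 2D quantum gravity}, Comm. Math. Phys. 147 (1992).
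\bibitem{Ked} K. Kedlaya, \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).
\bibitem{Kis} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.
\bibitem{Kis2} M. Kisin, \emph{The Fontaine--Mazur conjecture for ${\rm GL}_2$}, J. Amer. Math. Soc. 22 (2009).
\bibitem{LRL} K.-O. Lindahl, J. Rivera-Letelier, \emph{Optimal cycles in ultrametric dynamics and minimally ramified power series}, Compos. Math. 152 (2016).
\bibitem{LTXZ} R. Liu, N. X. Truong, L. Xiao, B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.
\bibitem{LWX} R. Liu, D. Wan, L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).
\bibitem{Lub} J. Lubin, \emph{Nonarchimedean dynamical systems}, Compos. Math. 94 (1994).
\bibitem{Pas} V. Pa\v{s}k\={u}nas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).
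\bibitem{Roz} S. Rozensztajn, \emph{On the locus of $2$-dimensional crystalline representations with a given reduction modulo $p$}, Algebra Number Theory 14 (2020).
\bibitem{Sav} D. Savitt, \emph{On a conjecture of Conrad, Diamond, and Taylor}, Duke Math. J. 128 (2005).
\end{thebibliography}
\end{document}
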